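\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[textwidth=17cm,textheight=24.5cm,centering]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\def\Z{\mathbb Z}\def\R{\mathbb R}\def\T{\mathbb T}\def\E{\mathbb E}
\def\D{\mathcal D}\def\cS{\mathcal S}\def\cR{\mathcal R}\def\g{\mathfrak g}
\def\eps{\epsilon}
\newcommand{\step}[1]{\par\medskip\noindent\textbf{#1}}

\begin{document}
\title[]{Pointwise convergence of double ergodic averages along real power sums of equal degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $a$ and $b$ be finite real linear combinations of real powers $t^\lambda$, $\lambda\ge0$, of the same degree. We prove that, in every measure preserving system and for all bounded $f,g$, the averages
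\[
\frac1N\sum_{n=1}^N f(T^{\lfloor a(n)\rfloor}x)g(T^{\lfloor b(n)\rfloor}x)
\]
converge almost everywhere. This covers $\alpha n^c,\beta n^c$ for every $c>0$, with arbitrary lower order terms, and all pairs of real polynomials of equal degree.
\end{abstract}
\maketitle

\section{Introduction}
Throughout, a \textbf{measure preserving system} $(X,\mathcal X,\mu,T)$ is a probability space with an invertible measure preserving map. A \textbf{power sum} is a finite sum $a(t)=\sum_\lambda a_\lambda t^\lambda$ with real coefficients and real exponents $\lambda\ge0$. Its degree is the largest $\lambda$ with $a_\lambda\ne0$. We study the averages
\begin{equation}\label{avg}
\frac1N\sum_{n=1}^N f(T^{\lfloor a(n)\rfloor}x)\,g(T^{\lfloor b(n)\rfloor}x)
\end{equation}
when $a$ and $b$ have the same degree. For real polynomials, this is the problem posed at the start of \cite{Xiao}.

The subject begins with Bourgain's double recurrence theorem of 1990.

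\begin{thm}[\cite{Bou}]
Let $a(t)=\alpha t$ and $b(t)=\beta t$ with $\alpha,\beta\in\Z$. Then \eqref{avg} converges almost everywhere for all $f,g\in L^\infty(\mu)$.
\end{thm}

Krause \cite{Kra} allowed one of the slopes to be irrational. For the pair $\lfloor n^c\rfloor,-\lfloor n^c\rfloor$, convergence was proved by Daskalakis \cite{Das} when $1<c<23/22$, and by Fornal and Krause \cite{FoK} when $1<c<7/6$. The result closest to ours is due to Xiao.

\begin{thm}[{\cite[Theorem 1.4]{Xiao}}]
Let $a(t)=\alpha t^c$ and $b(t)=\beta t^c$ with $1<c<2$ and $\alpha,\beta\in\R\setminus\{0\}$. Then \eqref{avg} converges almost everywhere for all $f,g\in L^\infty(\mu)$.
\end{thm}

We remove the restriction on $c$ and the requirement that $a$ and $b$ be proportional.

\begin{thm}\label{main}
Let $a$ and $b$ be power sums of the same degree $c>0$. For every measure preserving system and all $f,g\in L^\infty(\mu)$, the averages \eqref{avg} converge for $\mu$-a.e.\ $x$.
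\end{thm}

No Diophantine condition is imposed on the coefficients or the exponents. Examples are
\[
(\sqrt2\,n^2,\ \pi n^2),\qquad (n^3+\sqrt2\,n,\ 2n^3+n^{1/2}),\qquad (n^{\pi},\ n^{\pi}+n^2).
\]
In particular, Theorem \ref{main} settles the problem on real polynomials in \cite{Xiao}, including its model case $n^2,-n^2$. For fractional powers, the proof also reaches below $L^2\times L^2$.

\begin{thm}\label{Lp}
Let $a(t)=\alpha t^c$ and $b(t)=\beta t^c$, where $c>0$ is not an integer and $\alpha\neq\beta$ are non-zero reals. There is $p<2$ such that \eqref{avg} converges almost everywhere for all $f,g\in L^p(\mu)$.
\end{thm}

We do not treat unequal degrees. For integer polynomials, that case is proved in \cite{KMT,KMPWW}.

The proof has two parts. The first repeatedly thins the set of scales at which the averages can move. Its selection of frequencies goes back to \cite{Bou}, and one step is a version of the size lemma of \cite{LT}. The second part is an inverse theorem at one scale. It rests on theorems of Kravitz, Kuca and Leng \cite{KKL} and of Leng, Sah and Sawhney \cite{Leng,LSS}. It borrows degree lowering and the dual--difference interchange from \cite{PP}, stashing from \cite{Man}, seminorm smoothing from \cite{FrK}, and the use of $L^p$-improving estimates from \cite{KMT}. Degree lowering through nilsequences appears in \cite{PSS}, and symbols of nilsequences in \cite{GTZ}.

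\step{Structure of the paper.}
Section 2 deduces Theorems \ref{main} and \ref{Lp} from Theorem \ref{single}, which is proved in Section 3. Auxiliary results are in the appendices.

\step{Notation.}
We write $e(t)=\exp(2\pi it)$ and $e_\xi(x)=e(\xi x)$. The height of a reduced fraction $u/v$ is $\max(|u|,|v|)$. Norms on an interval or a circle use normalized measure, and $\|\cdot\|_I$, $\langle\cdot,\cdot\rangle_I$ refer to $L^2(I)$. The letters $C$ and $\kappa$ denote large and small positive constants. All constants may depend on $a$, $b$, and the data $\varphi$, $D$ fixed below.

\section{Reduction to Theorem \ref{single}}

\subsection{From transformations to flows}

\begin{prop}\label{flow}
Let $(S^t)_{t\in\R}$ be a measurable, measure preserving flow on a probability space. Let $F,G$ be bounded and uniformly Lipschitz along orbits. Then $\frac1N\sum_{n\le N}F(S^{a(n)}y)G(S^{b(n)}y)$ converges for a.e.\ $y$.
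\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
As in \cite{Xiao}, use the suspension flow on $X\times[0,1)$. Put $F(x,s)=\tau^{-1}\int_0^\tau f(T^{\lfloor s+t\rfloor}x)\,dt$, and define $G$ likewise. For $s<\tau$ we have $F(S^{a(n)}(x,s))=f(T^{\lfloor a(n)\rfloor}x)$ unless $\{a(n)\}\ge1-2\tau$. The sequence $\{a(n)\}$ is equidistributed or takes finitely many values \cite{Bos}. So for small $\tau$ the exceptional $n$ have density at most $2\tau$, and the same holds for $b$. By Proposition \ref{flow}, the limit points of \eqref{avg} have diameter $O(\tau)$ for a.e.\ $x$. Let $\tau\to0$.
\end{proof}

In Proposition \ref{flow}, constant terms can be absorbed into $F$ and $G$. The case $a=b$ follows from the pair $(a,2a)$ and the functions $FG,1$. So assume that $a(0)=b(0)=0$ and that
\[
w=b-a\quad\text{has degree } c'>0.
\]
We call the pair \textbf{transversal} if $c'=c$ and \textbf{tangential} if $c'<c$.

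Let $\mathsf E$ consist of the exponents of $a,b$ and the integers in $(0,c]$. We identify $\theta\in\R^{\mathsf E}$ with the power sum $\sum\theta_\lambda t^\lambda$, and put $|\theta|_N=\max_\lambda|\theta_\lambda|N^\lambda$. Let $\cR_Q\subset\R^{\mathsf E}$ be the set of \emph{polynomials} whose coefficients are rationals of height at most $Q$. For $r\in\cR_Q$, let $\mathfrak s(r)$ be the mean of the periodic sequence $e(r(n))$.

Fix an even probability density $\varphi\in C_c^\infty(-1,1)$. Let $n$ be uniform in $(N,2N]\cap\Z$, let $t_0,t_1,t_2$ be independent with density $\varphi$, and put
\[
(Z_0,Z_1,Z_2)=(t_0,\ a(n)+t_1,\ b(n)+t_2),\qquad
A_N(f,g)(x)=\E f(x+Z_1-Z_0)g(x+Z_2-Z_0).
\]
Then $A_N(e_\xi,e_\eta)=m_N(\xi,\eta)e_{\xi+\eta}$, where
\[
m_N(\xi,\eta)=\widehat\varphi(\xi)\widehat\varphi(\eta)\widehat\varphi(\xi+\eta)\,\E_n e(\xi a(n)+\eta b(n)).
\]
By Lemma \ref{weyl}, \eqref{riemann} and the decay of $\widehat\varphi$, for $K\ge2$ and $\tau\le1$,
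\begin{gather}
|m_N(\xi,\eta)|\ge1/K\ \Longrightarrow\ |\xi a+\eta b-r|_N\le K^C\text{ for some }r\in\cR_{K^C},\label{minor}\\
|\xi a+\eta b-r|_N\le\tau,\ r\in\cR_K\ \Longrightarrow\ 
m_N(\xi,\eta)=\widehat\varphi(\xi)\widehat\varphi(\eta)\widehat\varphi(\xi+\eta)\mathfrak s(r)+O(\tau+K^C/N).\label{major}
\end{gather}
In the tangential case, put
\[
\omega=(\omega_0,\omega_1,\omega_2)=\Bigl(\frac1{a_c},\frac1{w_{c'}},\frac{b_{c'}}{a_cw_{c'}}\Bigr),
\]
and let $\Xi_R$ be the set of combinations of the $\omega_i$ with rational coefficients of height at most $R$.

\begin{defn}\label{unif}
Let $I$ be an interval of length $L\asymp N^c$, with $L\ge100\max|Z_i|$, and put $\ell_*=LN^{c'-c}$. A function $z$ is \textbf{$R$-uniform} on $I$ if $\|z\|_J\le10$ for all subintervals $J$ of length $\ell_*$, and $|\langle z,\chi\rangle_I|<1/R$ for the following $\chi$:
\begin{itemize}
\item in the transversal case, all $\chi=e_\xi$;
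\item in the tangential case, all $\chi=e_\xi\psi$ with $\xi\in\Xi_R$, $|\psi|\le1$ and $|\psi'|\le R/\ell_*$.
\end{itemize}
\end{defn}

Theorem \ref{single} says that an $R$-uniform function contributes at most $\delta$ to $A_N$, where $R=\exp(\log^C(1/\delta))$. We assume it for the rest of this section.

\subsection{Thinning the set of scales}
Fix an integer $D\ge1$. Put $N_k=2^{k/(cD)}$ and $L_k=2^{\lceil k/D\rceil+C}$, where the integer $C$ is so large that $L_k$ is an admissible length in Definition \ref{unif}. For $1$-bounded $f,g$ on $\R$, write $X_k=A_{N_k}(f,g)$.

Fix $k_*$ and an interval of length $L_{k_*}$, and let $x$ be uniform in it. For $k\le k_*$, let $I_k=I_k(x)$ be the dyadic subinterval of length $L_k$ that contains $x$. These intervals form a filtration in which \emph{time runs towards smaller $k$}. A random set $\cS\subset\{0,\dots,k_*\}$ is \textbf{adapted} if the event $k\in\cS$ is determined by $I_k$. We call $k$ \textbf{central} if $x$ is at distance at least $L_k/8$ from the endpoints of $I_k$. In that case $X_k(x)$ depends only on the restrictions of $f,g$ to $I_k$.

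\begin{prop}\label{thin}
There is $\kappa>0$ such that the following holds for large $M$, uniformly in $f,g,k_*$. Every adapted $\cS$ with $|\cS|\le M$ contains an adapted $\cS'$ with $|\cS'|\le M^{1-\kappa}$ and this property: outside an event of probability $M^{-\kappa}$, for each central $k\in\cS$ there is a least central $k'\ge k$ in $\cS'$, and $|X_k-X_{k'}|\le M^{-\kappa}$.
\end{prop}

\begin{proof}[Proof of Proposition \ref{flow}]
Fix $\tau>0$. Start with $\cS=\{0,\dots,k_*\}$ and apply Proposition \ref{thin} until $M$ falls below a threshold $M_1$. The errors sum to $O(M_1^{-\kappa})$. Hence we can choose $M_1$, independently of $k_*$, so that with probability at least $1-\tau$ the range $[0,k_*]$ splits into $M_1$ intervals, on each of which the central values $X_k$ have diameter at most $\tau$.

Apply this to $[0,L_{k_*})$ and to its translate by $L_{k_*}/3$. Since $L_{k_*}/3\equiv\pm L_k/3\pmod{L_k}$, at a common point every $k$ is central for one of the two grids. Also $|X_{k+1}-X_k|\le C/D$ for $k\ge k_0(D)$, with $C$ independent of $D$. So outside a proportion $3\tau$ of the common points, $[k_0,k_*]$ splits into $2M_1$ intervals on which all the $X_k$ have diameter $O(\tau+1/D)$.

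Take $f(x)=F(S^xy)$ and $g(x)=G(S^xy)$, integrate in $y$, and let $k_*\to\infty$. Outside a set of $y$ of measure $3\tau$, the limit points of $A_N(f,g)(0)$ as $N\to\infty$ have diameter $O(\tau+1/D)$. Let $\tau\to0$ and $D\to\infty$. Then shrink the support of $\varphi$ and use the Lipschitz property. This shows that the averages over $(N,2N]$ converge a.e., and hence so do those over $[1,N]$.
\end{proof}

Proposition \ref{thin} follows from the next decomposition. Put $\delta=M^{-10}$, and take $R\ge M^{10}$ from Theorem \ref{single}. That theorem applies to $N_k$ when $k\ge\sqrt M$, and then $\exp(\log^{O(1)}M)=N_k^{o(1)}$.

\begin{prop}\label{blocks}
Let $M^{-1}\le\eps\le1$. There are $p=\log^{O(1)}M$ and stopping times $k_*=\sigma_0>\sigma_1>\cdots$ which cut $[\sqrt M,k_*]$ into blocks $(\sigma_{j+1},\sigma_j]$, whose expected number is at most $p\eps^{-2}$. With probability at most $1/M$, the last block is declared exceptional when it begins. Every other block has a function $Y_j$, determined at time $\sigma_j$, with the following property. For each $k\le\sigma_j-p$ in the block, we can write on $I=I_k$
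\[
f=F+u+z,\qquad g=G+v+z',
\]
where
\begin{enumerate}
\item[(i)] $\|u\|_I+\|v\|_I\lesssim\eps$ and $|u|,|v|\le e^p$;
\item[(ii)] $z$ and $z'$ are $R$-uniform;
\item[(iii)] $A_{N_k}(F,G)-Y_j$ has $L^1$ norm $O(\delta)$ on the central part of $I$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Proposition \ref{thin}]
Let $\kappa_1<1$ be the constant of Lemma \ref{pert}, and take $\eps^2=M^{-1+\kappa_1/4}$. We may assume $p\ge\log^2M$. With $A=A_{N_k}$,
\[
X_k-A(F,G)=A(z,g-v)+A(F,z')+A(u,g)+A(f,v)-A(u,v).
\]
Apply Theorem \ref{single} to the first two terms and Lemma \ref{pert} to the others. For $k$ as in Proposition \ref{blocks}, this gives
\[
\mathbb P\bigl(k\text{ is central and }|X_k-Y_j|>2\eps^{\kappa_1}\bigm|I_k\bigr)\le2\eps^{2+\kappa_1}.
\]
Since $\cS$ is adapted, the probability that this happens for some such $k\in\cS$ is at most $2M\eps^{2+\kappa_1}\le2M^{-\kappa_1/8}$.

Let $\cS'$ consist of the elements of $\cS$ below $\sqrt M$ and the first $2p$ elements of $\cS$ in each block. Given $I_k$, the time $k$ is central with probability $3/4$, and this is decided by $I_{k-3D}$. So, outside an event of probability $1/M$, in every block with more than $2p$ elements of $\cS$, one of those numbered $p+1,\dots,2p$ is central. Off the events listed so far, we get $|X_k-X_{k'}|\le4\eps^{\kappa_1}$.

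Finally, $\E|\cS'|\lesssim\sqrt M+p^2\eps^{-2}$. Keep only the first $M^{1-\kappa_1/8}$ elements of $\cS'$, and use Markov's inequality.
\end{proof}

\subsection{Proof of Proposition \ref{blocks} in the transversal case}
There are four steps. The constructions for $f$ in the first two are also made for $g$.

\step{Step 1. Trigonometric models.}
We keep a growing list $\xi_1,\xi_2,\dots$ of frequencies, with repetitions allowed. At time $k$, let $F_k=\sum_jc_je_{\xi_j}$ minimize
\[
\|f-F_k\|_{I_k}^2+\sum_j|c_j|^2.
\]
As long as $|\langle f-F_k,e_\xi\rangle_{I_k}|\ge1/R$ for some $\xi$, append $\xi$ and minimize again. Each addition lowers the minimum by at least $R^{-2}/2$. At the end, $f-F_k$ is $R$-uniform. Let $\Phi_k\in[0,1]$ be the final minimum.

The pair $(F_k,c)$ is the orthogonal projection of $(f,0)$ onto a subspace of $L^2(I_k)\oplus\ell^2$, and every earlier model lies in that subspace. By Pythagoras, for stopping times $\sigma\ge\tau$,
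\begin{equation}\label{energy}
\E\|F_\tau-F_\sigma\|_{I_\tau}^2\le\E(\Phi_\sigma-\Phi_\tau).
\end{equation}
The same comparison shows that the expected final length of the list is at most $2R^2$. Put $B=R^3$. If either list would exceed length $B$, we stop and begin the exceptional block. This has probability at most $4/R$. Before that time, $\sum|c_j|\le\sqrt B$.

\step{Step 2. Clusters and weights.}
At time $k$, join two indices if their frequencies differ by at most $B^{10}/L_k$. Call the connected components \emph{clusters}. Each cluster lies in a cluster at every later time. Let $F_{k,\mathcal C}$ be the part of $F_k$ indexed by the cluster $\mathcal C$. Characters from distinct clusters have inner product at most $B^{-10}$ on $I_k$. With the normal equations $\langle f-F_k,e_{\xi_j}\rangle_{I_k}=c_j$, this gives
\[
\sum_{\mathcal C}\|F_{k,\mathcal C}\|_{I_k}^2\le2,\qquad
\operatorname{Re}\langle f,F_{k,\mathcal C}\rangle_{I_k}\ge\|F_{k,\mathcal C}\|_{I_k}^2-B^{-9}.
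\]
We claim that there is a random measure $\varpi$ on the final list such that
\begin{equation}\label{weights}
\|F_{k,\mathcal C}\|^2_{I_k}\le\varpi(\mathcal C)\ \text{ for all }k,\mathcal C,\qquad \E\|\varpi\|\lesssim\log B.
\end{equation}

Fix $\lambda=2^iB^{-2}\le2$ with $i\ge0$. Select $(k,\mathcal C)$ if $\|F_{k,\mathcal C}\|_{I_k}^2\ge\lambda$ and $\mathcal C$ contains no cluster selected earlier. Let $n_\lambda$ be the expected number of selections. Let $P$ be the sum of the functions $1_{I}F_{k,\mathcal C}/\|F_{k,\mathcal C}\|_I$ over all selections on all intervals $I=I_k$. Then $\operatorname{Re}\E f\overline P\ge\sqrt\lambda\,n_\lambda/2$.

If two selections are made on intervals $I'\subset I$, they lie in distinct clusters at the later time. So the product of their functions has mean at most $B^{-7}$ on $I'$. Each selection has at most $B$ predecessors, whence $\E|P|^2\le2n_\lambda$. By Cauchy--Schwarz, $n_\lambda\le8/\lambda$.

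Now give mass $B^{-2}$ to every index. For each $\lambda$, add mass $2\lambda$ to one index of each selected cluster. This proves \eqref{weights}.

\step{Step 3. The blocks.}
Let $Q=B^{O(1)}$ be the bound in \eqref{minor} for $K=B^2$. For $\xi$ in the list of $f$ and $\eta$ in the list of $g$, define the \emph{level} of the pair by
\[
l(\xi,\eta)=\sup\{k\ge\sqrt M/2:\ |\xi a+\eta b-r|_{N_k}\le1\text{ for some }r\in\cR_Q\}\in\Z\cup\{\pm\infty\}.
\]
The norms $|\cdot|_{N_k}$ grow at least geometrically in $k$. Let $p_1$ be a large multiple of $\log B$, and let $k\ge\sqrt M$. If $l\le k-p_1$, then $|m_{N_k}(\xi,\eta)|\le B^{-2}$ by \eqref{minor}. If $l\ge k+p_1$, then by \eqref{major} the multiplier is within $O(B^{-2})$ of a number independent of $k$.

Call a pair \emph{$(k,\sigma)$-active} if $k-p_1\le l\le\sigma-2p_1$. For every other pair, $m_{N_j}(\xi,\eta)$ is constant up to $O(B^{-2})$ on $k\le j\le\sigma-3p_1$.

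Suppose that a block begins at $\sigma$. The \emph{cost} of a family of clusters at time $\sigma$, taken from both lists, is the sum of the corresponding $\|F_{\sigma,\mathcal C}\|^2_{I_\sigma}$ and $\|G_{\sigma,\mathcal C}\|^2_{I_\sigma}$. Let $\sigma^*$ be the least $k\ge\sqrt M$ for which a family of cost at most $\eps^2$ meets every $(k,\sigma)$-active pair. Then $\sigma^*\le\sigma$. Let $u_0,v_0$ be the parts of $F_\sigma,G_\sigma$ in such a family. The next block begins at the first $k<\sigma$ at which one of the following holds:
\begin{enumerate}
\item[(a)] $k<\sigma^*$;
\item[(b)] $\|F_k-F_\sigma\|_{I_k}^2+\|G_k-G_\sigma\|_{I_k}^2>\eps^2$;
\item[(c)] $\|u_0\|_{I_k}^2+\|v_0\|_{I_k}^2>4\eps^2$.
\end{enumerate}
Within the block, put $F=F_\sigma-u_0$, $u=F_k-F$ and $z=f-F_k$, and do the same for $g$. No $(\sigma^*,\sigma)$-active pair occurs in $(F,G)$. So (i)--(iii) hold with $Y=A_{N_{\sigma-3p_1}}(F,G)$.

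\step{Step 4. Counting the blocks.}
By \eqref{energy}, rule (b) ends at most $2\eps^{-2}$ blocks on average. The quantity in (c) is a non-negative martingale that starts below $2\eps^2$. So (c) ends a given block with conditional probability at most $1/2$. It remains to count the blocks ended by (a).

Fix $x$. Form the bipartite graph on the two final lists whose edges are the pairs of finite level. For each edge write $\xi a+\eta b=r+\vartheta$ as in the definition of the level. Around a cycle of length $O(\log B)$, the alternating sum of the $\xi a+\eta b$ vanishes. The alternating sum of the $r$ has denominators $\exp(\log^{O(1)}M)$ and coefficients $O(e^{-\kappa\sqrt M})$, so it vanishes too. Hence so does the alternating sum of the $\vartheta$.

It is therefore impossible that one edge of such a cycle has level $l$ while all others have level at least $l+p_1$: the first has $|\vartheta|_{N_{l+1}}>1$, and the others have $|\vartheta|_{N_{l+1}}\le1/B$. By Lemma \ref{cover}, we can assign each edge to one of its endpoints so that every index receives only $O(p_1^2)$ distinct levels.

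Consider a block $(\sigma',\sigma]$ ended by (a). Say that it \emph{uses} an index if that index receives a level in $[\sigma'-2p_1,\sigma]$. Each index is used by $O(p_1^3)$ blocks.

Let a $(\sigma',\sigma)$-active pair lie in $\mathcal C\times\mathcal C'$, for clusters at time $\sigma$. These have diameter at most $B^{11}/L_\sigma$. So all pairs in $\mathcal C\times\mathcal C'$ have level within $p_1$ of that of the active pair. Consequently all of $\mathcal C$, or all of $\mathcal C'$, is used. The fully used clusters thus meet every $(\sigma',\sigma)$-active pair, and their cost exceeds $\eps^2$ because $\sigma'<\sigma^*$. By \eqref{weights}, rule (a) ends $O(p_1^4\eps^{-2})$ blocks on average. \qed

\subsection{Proof of Proposition \ref{blocks} in the tangential case}
There are three steps. Put $\ell_k=N_k^{c'}$ and $B=R^{10}\ge|\Xi_R|$. Let $Q=B^{O(1)}$ be the bound in \eqref{minor} for $K=B^{10}$. Let $p_1$ be a large multiple of $\log Q$, and let $\log W$ be a large multiple of $p_1$.

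\step{Step 1. Removing Diophantine coincidences.}
Consider combinations of $d=O(1)$ given reals with rational coefficients of height $Q^{O(1)}$. Any $d+1$ of them satisfy a non-trivial integer relation with coefficients $Q^{O(1)}$. So their non-zero absolute values lie in $d$ intervals of the form $[t,Q^{O(1)}t]$.

Apply this to the numbers $h\cdot\omega$, where $h\in\mathbb Q^3$ has height at most $Q^3$. Remove the $k$ for which $1/\ell_k$ is within a factor $W^2$ of one of the three intervals. On each remaining interval of $k$, every $|h\cdot\omega|\ell_k$ stays below $W^{-2}$ or above $W^2$. Project $\omega$ orthogonally to all $h$ of the first kind, and rescale to restore $\omega_0$. By Cramer's rule we obtain $\omega'$, with $\omega'_0=\omega_0$, such that throughout the interval
\begin{equation}\label{sep}
|\omega'-\omega|\le\frac1{W\ell_k},\qquad h\cdot\omega'=0\ \text{ or }\ |h\cdot\omega'|\ge\frac W{\ell_k}\quad\text{for all such }h.
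\end{equation}
Define $\Xi'$ as $\Xi_R$, with $\omega'$ in place of $\omega$.

Apply the same observation to each coefficient $\vartheta_\lambda$ of $\xi a+\eta b-r$, for $\xi,\eta\in\Xi'$ and $r\in\cR_Q$. After removing further $k$, each $|\vartheta_\lambda|N_k^\lambda$ stays below $1/W$ or above $W$. Altogether we have removed $O(p_1)$ values of $k$, which become singleton blocks. There remain $O(1)$ intervals of $k$, which we treat separately. On each of them, \eqref{minor} and \eqref{major} give
\begin{equation}\label{const}
m_{N_k}(\xi,\eta)=m(\xi,\eta)+O(B^{-10})\qquad(\xi,\eta\in\Xi'),
\end{equation}
with $m$ independent of $k$.

\step{Step 2. An entropy for Gram matrices.}
Let $j$ run over the interval, extended downwards by $3p_1$. Let $J_j\ni x$ be the dyadic interval of length $\asymp\ell_{j+2p_1}$; it is much shorter than $I_j$. Put
\[
V_j(x)=\Bigl((\langle f,e_\xi\rangle_{J_j})_{\xi\in\Xi'},\ (\overline{\langle g,e_\eta\rangle}_{J_j})_{\eta\in\Xi'}\Bigr).
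\]
This is a martingale for the filtration $(J_j)$. By \eqref{sep}, distinct $e_\xi$, $\xi\in\Xi'$, have inner product at most $B^{-10}$ on $J_j$. In particular $|V_j|\le2$. Define
\[
\rho_j=\E(V_jV_j^*\mid I_j)+B^{-2}\,\mathrm{Id},\qquad \Psi_j=\operatorname{tr}\psi(\rho_j),\qquad\psi(t)=t\log(B^2t).
\]
Then $0\le\Psi_j\lesssim\log B$. For $s,t\ge B^{-2}$ we have $\psi'(s)\ge1$ and
\[
\psi(t)-\psi(s)-\psi'(s)(t-s)\ge(\sqrt t-\sqrt s)^2.
\]
Sum this over pairs of eigenvalues of two matrices, weighted by the squared inner products of the eigenvectors. This gives the same inequality under the trace (Klein's inequality).

Stopping times $\sigma\ge\tau$ for $(I_j)$ are also stopping times for $(J_j)$. Therefore $\E(\rho_\tau-\rho_\sigma\mid I_\sigma)=\E((V_\tau-V_\sigma)(V_\tau-V_\sigma)^*\mid I_\sigma)$, and
\begin{equation}\label{klein}
\E(\Psi_\tau-\Psi_\sigma)\ge\E|V_\tau-V_\sigma|^2+\E\|\rho_\tau^{1/2}-\rho_\sigma^{1/2}\|_{HS}^2.
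\end{equation}
If a block begins at $\sigma$, the next begins at the first $k<\sigma$ with
\[
\E\bigl(|V_{k-3p_1}-V_{k-p_1}|^2+\|\rho_{k-p_1}^{1/2}-\rho_\sigma^{1/2}\|_{HS}^2\bigm|I_k\bigr)>\eps^2.
\]
By \eqref{klein}, the expected number of such endings is at most $\eps^{-2}\sum_i\E(\Psi_{\sigma_{i+1}-3p_1}-\Psi_{\sigma_i})$. Splitting $i$ into residue classes modulo $3p_1+1$ and telescoping, we bound this by $O(\eps^{-2}p_1\log B)$.

\step{Step 3. The decomposition.}
For a vector function $V=(V^1,V^2)$, write $F[V]=\sum_\xi V^1_\xi e_\xi$ and $G[V]=\sum_\eta\overline{V^2_\eta}e_\eta$. Let $k<\sigma$ lie in the block that begins at $\sigma$, and put $z=f-F[V_{k-3p_1}]$. On each interval $J_{k-3p_1}$, which has length $\asymp\ell_{k-p_1}$, this function has norm at most $2$ and coefficients $O(B^{-9})$ on $\Xi'$. By \eqref{sep}, each test function of Definition \ref{unif} is there within $O(1/B)$ of a multiple of some $e_\xi$ with $\xi\in\Xi'$. So $z$ is $R$-uniform. Define $z'$ likewise.

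Next we change the coefficients slightly so that their Gram matrix becomes $\rho_\sigma$, in the manner of Uhlmann's theorem on purifications. Let $U$ be a vector function whose entries are the first $2|\Xi'|$ non-constant Walsh functions on each interval $J_{k-p_1}$. On each $I'=I_{k-p_1}\subset I$, put
\[
V'=V_{k-p_1}+B^{-1}U,\qquad V=\rho_\sigma^{1/2}\rho_{k-p_1}^{-1/2}V'.
\]
The mean of $V'V'^*$ on $I'$ is $\rho_{k-p_1}$. Hence $VV^*$ has mean $\rho_\sigma$ there, and $\|V-V'\|_{I'}=\|\rho_\sigma^{1/2}-\rho_{k-p_1}^{1/2}\|_{HS}$. Also $|V|\lesssim B$, and $V$ is constant on dyadic intervals of length $\gtrsim\ell_{k+p_1}/B$. Take $F=F[V]$ and $u=F[V_{k-3p_1}-V]$, and likewise for $g$. Then (i) holds.

For (iii), recall that $Z_2-Z_1=O(\ell_k)$. In $A_{N_k}(F,G)$ we may therefore evaluate $V^2$ at the same point as $V^1$, with $L^1$ error $B^{O(1)}\ell_k/\ell_{k+p_1}$. Expand $h=V^1_\xi\overline{V^2_\eta}-(\rho_\sigma)_{\xi\eta}$ in a Fourier series on $I$. Its frequency $\zeta$ gets multiplied by $m_{N_k}(\xi+\zeta,\eta)$.

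The coefficient of $t^c$ in $(\xi+\zeta)a+\eta b$ is $(\xi+\eta+\zeta)/\omega_0$. By \eqref{minor} and \eqref{sep}, the multiplier is at most $B^{-10}$ unless $|\zeta|\lesssim Q/L_k$ or $|\zeta|\ge1/\ell_k$. In the first range $h$ has $L^2$ norm at most $Q^{O(1)}L_{k-p_1}/L_k$, since it has mean zero on each $I'$. In the second range it has norm at most $B^{O(1)}(\ell_k/\ell_{k+p_1})^{1/2}$, since it is a step function. By the choice of $p_1$ and \eqref{const}, (iii) holds with
\[
Y=\sum_{\xi,\eta\in\Xi'}m(\xi,\eta)(\rho_\sigma)_{\xi\eta}\,e_{\xi+\eta}.
\]
This proves Proposition \ref{blocks}. \qed

\subsection{Proof of Theorem \ref{Lp}}
Define $C_N$ as $A_N$, with $n$ uniform in the real interval $[N,2N]$. Since $c\notin\Z$, only $r=0$ occurs in \eqref{minor} when $K\le N^\kappa$. So the multipliers of $A_N$ and $C_N$ differ by $O(N^{-\kappa})$. Theorem \ref{single} also holds for $C_N$, by the Schur test at the end of Subsection \ref{final}. On each interval of length $L$, split $1$-bounded $f,g$ into their Fourier terms of size at least $1/R$ and $R$-uniform remainders. After transference to the suspension flow, this gives, for every $A$,
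\[
\|A_N(F,G)-C_N(F,G)\|_1\lesssim_A(\log N)^{-A}\|F\|_\infty\|G\|_\infty.
\]

By Lemma \ref{impr} and interpolation, $\|A_N(f,g)\|_1\lesssim\|f\|_r\|g\|_r$ on the circle for some $r<2$. By H\"older's inequality, $\|A_N(F,G)\|_{r/2}\lesssim\|F\|_r\|G\|_r$ on the flow. Fix $p$ with $\max(r,4/3)<p<2$. Let $F,G\ge0$ lie in $L^p$, and at $N=2^k$ truncate them at height $k^{C}$. The two estimates and the Borel--Cantelli lemma give
\[
\limsup_kA_{2^k}(F,G)\le\sup_NC_N(F,G)\quad\text{a.e.}
\]
Lacey \cite{Lac} proved that the bilinear maximal function maps $L^p\times L^p$ to $L^{p/2}$ for $p>4/3$. By transference, so does the right side.

Take for $F,G$ the lifts of $\sum_{|j|\le4}|f|\circ T^j$ and $\sum_{|j|\le4}|g|\circ T^j$. It follows that the upper limit of the modulus of \eqref{avg} has $L^{p/2}$ norm $O(\|f\|_p\|g\|_p)$. Now approximate $f,g$ by bounded functions and apply Theorem \ref{main}. \qed

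\section{Proof of Theorem \ref{single}}
We identify the interval of Definition \ref{unif} with the circle $\T=\R/L\Z$.

\begin{thm}\label{single}
There is $C$ such that the following holds for every fixed $A$ and all large $N$. Let $(\log N)^{-A}\le\delta\le1/10$ and $R=\exp(\log^C(1/\delta))$. If $z$ is $R$-uniform, then
\[
\|A_N(z,v)\|_{L^1(\T)}+\|A_N(v,z)\|_{L^1(\T)}\le\delta\|v\|_{L^2(\T)}\qquad(v\in L^2(\T)).
\]
\end{thm}

\step{Proof strategy for Theorem \ref{single}.}
Taylor expansion gives control by a Gowers norm at a short scale, and an induction on scales makes this control global. In the tangential case, degree lowering then gives Fourier control. While all bounds are still polynomial, we pass from bounded functions to $L^2$. In the transversal case, we then lower the degree by means of nilsequences.

\subsection{Preliminaries}
A quantity is \textbf{controlled} if it is at most $\delta^{-O(1)}$, and \textbf{large} if its modulus is at least $\delta^{O(1)}$. The letter $K$ denotes a controlled quantity that may change. From Subsection \ref{nil} on, $\delta^{-O(1)}$ is replaced by $\exp(\log^{O(1)}(1/\delta))$. We assume only that $\log(1/\delta)$ is at most a fixed power of $\log\log N$. Thus controlled quantities are $N^{o(1)}$, and the earlier results stay available after this change.

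We say that $f$ \textbf{correlates} with $\chi$ if $\int f\chi$ is large. A function is \textbf{$\ell$-slow} if it is $1$-bounded and $K/\ell$-Lipschitz. Let $\mathcal M$ be the class of products of a character and an $\ell_*$-slow function. Put
\[
\Lambda(f_0,f_1,f_2)=\int_\T f_0\,A_N(f_1,f_2)=\E\int_\T\prod_{i=0}^2f_i(x+Z_i)\,dx.
\]
For $\ell\ge1$, define $\Lambda_\ell$ by adding to $Z_0$ an independent uniform element of $[0,\ell-1]$, so that $\Lambda_1=\Lambda$. The \textbf{dual function} $\D_i$ of slot $i$ is defined by $\Lambda_\ell=\int f_i\D_i$. If $\Lambda_\ell$ is large and $\|f_i\|_2\le1$, then it stays large with $\overline{\D_i}$ in place of $f_i$.

We call two distinct slots \textbf{far}, except for slots $1,2$ in the tangential case. Let $\|f_i\|_2,\|f_j\|_2\lesssim1$, and let the third function be $1$-bounded. Suppose that $i,j$ are far, or that $\|f_i\|_J\lesssim1$ whenever $|J|=\ell_*$. By Lemma \ref{impr}, with $q<2$ as there,
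\begin{equation}\label{trunc}
\text{replacing $f_j$ by $f_j1_{|f_j|\le K}$ changes $\Lambda$ by }O(K^{1-2/q}).
\end{equation}

For $\sigma=(\ell_1,\dots,\ell_s)$, let $h,h'$ be independent and uniform in $\prod_j[0,\ell_j]$. For $\iota\in\{0,1\}^s$, let $h^\iota$ have $j$th entry $h_j$ or $h_j'$ according as $\iota_j=0$ or $1$. With $\mathsf C$ denoting conjugation, put
\[
\Delta_{h,h'}f(x)=\prod_\iota\mathsf C^{|\iota|}f(x+h_1^\iota+\dots+h_s^\iota),\qquad\|f\|_\sigma^{2^s}=\E\int\Delta_{h,h'}f.
\]
For $\sigma=(L,\dots,L)$ this is the Gowers norm $U^s$. The Gowers--Cauchy--Schwarz inequality states that
\begin{equation}\label{gcs}
\Bigl|\E_hF(h)\prod_ju_j(h)\Bigr|^{2^s}\le\E_{h,h'}\prod_\iota\mathsf C^{|\iota|}F(h^\iota)
\end{equation}
whenever $u_j$ is $1$-bounded and independent of $h_j$.

We also use two standard properties of box norms with general differencing sets. First, by Cauchy--Schwarz, a large norm stays large if one set is replaced by a smaller set under which it is almost invariant. Second, if $s\ge2$ and $f$ has controlled Lipschitz constant, a piece of a lattice of controlled spacing can be replaced by the surrounding box. This is because the average over the other differences is a non-negative Lipschitz function of the remaining one.

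\begin{lemma}\label{two}
Let $\|f_0\|_2,\|f_1\|_2\le1$ and $|f_2|\le1$, and let $\Lambda$ be large.
\begin{enumerate}
\item[(i)] If $f_0=e_\zeta$, then $f_1$ correlates with some $e_\xi\psi\in\mathcal M$. In the tangential case, $\xi$ is within $K/\ell_*$ of $\Xi_K$, and $\zeta$ lies in a set of controlled size that does not depend on $f_1,f_2$.
\item[(ii)] If $f_1\in\mathcal M$, then $f_0$ correlates with a character.
\end{enumerate}
The same holds with slots $1$ and $2$ exchanged.
\end{lemma}

\begin{proof}
(i) We have $\Lambda=\sum_{\xi+\eta=-\zeta}m_N(\xi,\eta)\widehat f_1(\xi)\widehat f_2(\eta)$, and $\xi a+\eta b=-\zeta b-\xi w$. Split $f_2$ by a smooth partition of unity in frequency, at scale $1/\ell_*$. The pieces on which $m_N$ is nowhere large contribute little in total. By \eqref{minor} for the coefficient of $t^{c'}$, only a controlled number of pieces remain, so one has a large contribution. The dual function $\D_1$ formed with this piece is $O(1)$ and has spectrum in an interval of length $O(1/\ell_*)$. Hence it is a bounded multiple of an element of $\mathcal M$.

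In the tangential case, $\theta=\xi a+\eta b$ satisfies $\zeta=-\omega_0\theta_c$ and $\xi=\omega_2\theta_c-\omega_1\theta_{c'}$. So the other assertions follow from \eqref{minor}.

(ii) Let $f_1=e_\xi\psi$ and $y=x+Z_2$. Restrict $n$ to one of a controlled number of intervals $J$, so short that $\psi(y+Z_1-Z_2)$ is nearly a function of $y$ alone. Absorb this function into $f_2$. What remains is a bilinear form with multiplier $\E1_J(n)e(\xi(Z_1-Z_2)+\zeta(Z_0-Z_2))$ at the frequency $\zeta$ of $f_0$. By Lemma \ref{weyl}(ii) for the coefficient of $t^c$, this is large for only a controlled number of $\zeta\in L^{-1}\Z$. So one of the $\widehat f_0(\zeta)$ is large.
\end{proof}

\begin{lemma}\label{inter}
Let $\D_i$ be a dual function of $\Lambda_\ell$, formed from $1$-bounded $f_j$. Suppose that $\E_h\int(\Delta_{h,h^0}\D_i)\chi_h$ is large, for some fixed $h^0$ and $1$-bounded $\chi_h$. Then for a large proportion of $(h,h')$, the form $\Lambda_\ell$ is large with $\prod_\iota\mathsf C^{|\iota|}\chi_{h^\iota}$ in slot $i$ and $\Delta_{h,h'}f_j$ in each other slot $j$.
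\end{lemma}

\begin{proof}
The only factor of $\Delta_{h,h^0}\D_i(x)$ that depends on every $h_j$ is $\D_i(x+h_1+\dots+h_s)$. Write it as an expectation over $(Z_0,Z_1,Z_2)$. For fixed $x$ and $Z$, apply \eqref{gcs} to its integrand times $\chi_h(x)$. Then use H\"older's inequality in $(x,Z)$.
\end{proof}

\subsection{Control by a Gowers norm}
In this subsection the $f_i$ are $1$-bounded. We use the following case of \cite[Theorem 1.6]{KKL}.

\begin{thm}\label{kkl}
Fix distinct polynomial maps $P_0=0,P_1,\dots,P_k:\Z\to\Z^{d_0}$ with integer coefficients and no constant term. Suppose that $P_1-P_j$ has the maximal degree $d$, with leading coefficient $v_j$, for every $j\ne1$. Let $H\ge C\delta^{-C}$ and $U\ge CH^d$, and let $F_j$ be $1$-bounded on $[U]^{d_0}$ and zero elsewhere. If $|\E_{x\in[U]^{d_0}}\E_{h\in[H]}\prod_jF_j(x+P_j(h))|\ge\delta$, then the normalized box norm of $F_1$ along the progressions $v_j\cdot[-H^d,H^d]$, each repeated $O(1)$ times, is $\gtrsim\delta^C$.
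\end{thm}

\begin{lemma}\label{local}
Put $d=\lceil c\rceil$, and let $\kappa$ be small. Suppose that $\Lambda_\ell$ is large, where $1\le\ell\le L$.
\begin{enumerate}
\item[(i)] If $\ell\le LN^{-\kappa}$, then $\|f_0\|_{(\ell',\dots,\ell')}$ is large, with $O(1)$ entries $\ell'=\ell(L/\ell)^{1/(2d+1)}$.
\item[(ii)] If $\ell\ge LN^{-\kappa}$, then $\|f_0\|_{U^3}$ is large.
\end{enumerate}
\end{lemma}

\begin{proof}
There are three steps.

\step{Step 1. Making a second function slow.}
Average $f_0$ over the continuous shifts in $Z_0$, and take a Fej\'er mean. This gives an average $\psi$ of translates of $f_0$, with spectrum in $[-K/\ell,K/\ell]$. Its box norms are at most those of $f_0$. The integral $\int_\T|\mathcal Tf_2|$ is large, where
\[
\mathcal Tv(y)=\E_n\psi(y-a(n))(\varphi*v)(y+w(n)).
\]
We claim that there are an $\ell$-slow $v$ and a controlled function $\xi(y)$, constant in the transversal case, such that
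\begin{equation}\label{slowed}
\int_\T\bigl|\E_ne(\xi(y)w(n))\,\psi(y-a(n))\,v(y+w(n))\bigr|\,dy\quad\text{is large.}
\end{equation}

Put $\ell_1=\max(\ell,\ell_*)$, and use unnormalized norms on $\R$. For a large proportion of the intervals $J$ of length $\ell_1$, the function $u=f_21_{CJ}$ has $\|\mathcal Tu\|_2^2/\ell_1$ large. Split $u=\sum u_j$ smoothly in frequency, at scale $1/\ell$. The spectra of the $\mathcal Tu_j$ have controlled overlap. By Plancherel,
\[
\sum_j\int|u_j|^2(1+\operatorname{dist}(y,J)/\ell_1)^2\,dy\lesssim\ell_1.
\]
So some $u_j$ has a scalar multiple $e_\xi v$ such that
\[
\int|v|^2(1+\operatorname{dist}(y,J)/\ell_1)^2\,dy=\ell_1,\qquad\|v'\|_2\lesssim\|v\|_2/\ell,\qquad\|\mathcal T(e_\xi v)\|_2^2/\ell_1\text{ is large}.
\]
The decay of $\widehat\varphi$ shows that $\xi$ is controlled.

If $\ell\ge\ell_*$, then $|v|\lesssim1$. Otherwise truncate $v$ radially at a controlled height. This is harmless by Lemma \ref{impr}, and it does not increase $\|v'\|_2$. In both cases, mollify at scale $\ell/K$, discard the part of $v$ at distance more than $K\ell_1$ from $J$, and select one piece of a partition of unity. After division by $K$, the function $v$ is $\ell$-slow and supported in an interval of length $\ell_1/2$. Moreover, $\varphi*(e_\xi v)$ is again $e_\xi$ times an $\ell$-slow function.

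Finally, glue these functions over a $K\ell_1$-separated family of the $J$, still of large proportion. If $L/\ell_1$ is controlled, a single $J$ suffices. This proves \eqref{slowed}.

\step{Step 2. Proof of (i).}
Put $H=N(\ell/L)^{2/(2d+1)}$, which is at least a positive power of $N$. In \eqref{slowed}, restrict to $n=n_0+h$ with $h\in[H]$, and remove the absolute value by a $1$-bounded factor $f(y)$. Inside $\psi$ and $v$, replace $a$ and $w$ by their Taylor polynomials $\sum\alpha_jh^j$ and $\sum\gamma_jh^j$ of degree $d$. The remainders are $O(L(H/N)^{d+1})=O(\ell(H/N)^{1/2})$, which is negligible.

In the phase, replace $w$ by a Taylor polynomial $P$ of sufficiently high degree $d'$. There are polynomials $P_j$ with $P(h)=\sum_{j=0}^{d'}P_j(m+jh)$ for all $m$. So the phase is a product of $1$-bounded functions of $(y,m+jh)$.

Pull all these functions back to a large box in $\Z^{2d+1}$, by the map
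\[
(\mathbf m,\mathbf m',m)\mapsto\Bigl(y-\sum_{j=1}^d\alpha_jm_j+\sum_{j=1}^d\gamma_jm_j',\ m\Bigr).
\]
The shifts become the fixed polynomial maps $(h,\dots,h^d;0;0)$ for $\psi$, $(0;h,\dots,h^d;0)$ for $v$, and $(0;0;jh)$. Apply Theorem \ref{kkl} and average in $y$. Then $\psi$ has a large box norm along progressions of length $\asymp H^d$, with steps $\alpha_d$ and $\alpha_d+\gamma_d$. Both steps have size $\asymp N^{c-d}\le1$, and $N^{c-d}H^d\asymp\ell'$. The two properties of box norms give (i).

\step{Step 3. Proof of (ii).}
As $\kappa$ is small, we may drop all terms of degree less than $c$ inside $\psi$ and $v$.

In the transversal case, Cauchy--Schwarz in $n$ removes the phase. We then replace the sum by an integral and substitute $m=(n/N)^c$. Thus
\[
\int_1^{2^c}\Bigl|\int f(y)\psi(y-a_cN^cm)v(y+w_cN^cm)\,dy\Bigr|^2dm
\]
is large. By the generalized von Neumann inequality for linear forms, $\|\psi\|_{U^3}$ is large.

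In the tangential case $v$ drops out, and $\psi(y-a(n))$ is nearly constant on intervals of $n$ of length $N^{1-2\kappa}$. By Lemma \ref{weyl}(i) and pigeonholing, there is $r\in\cR_K$ such that $|\xi(y)w-r|_N\le N^{C\kappa}$ on a set of $y$ that contributes a large amount. On this set, $\xi(y)w-r$ is a fixed power sum plus a multiple of $t^{c'}$, up to a negligible error. Apply \eqref{riemann}, substitute $m=(n/N)^c$, and remove the fixed power sum by Cauchy--Schwarz in $m$. For a large proportion of $h\in\T$ we find that
\[
\int_\T\Bigl|\int_1^{2^c}e(\tau_h(y)m^{c'/c})\,\Delta_{h,0}\psi(y-a_cN^cm)\,dm\Bigr|\,dy\quad\text{is large},
\]
with some real function $\tau_h$.

Restrict this operator to $|\tau_h|\ge K$, and rescale $a_cN^c$ to $1$. Its $TT^*$ kernel is an integral in $u$ with phase $\tau_h(y)(y-u)^{c'/c}-\tau_h(y')(y'-u)^{c'/c}$. In the variable $(y-u)^{c'/c}$, the second derivative has size $\gtrsim K|y-y'|$. So the kernel is $O((K|y-y'|)^{-1/2})$, and the operator has norm $O(K^{-1/4})$.

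We may therefore take $\tau_h$ controlled, and then constant by pigeonholing. The operator is now a convolution with a bounded kernel. Hence $\Delta_{h,0}\psi$ has a large Fourier coefficient, and $\|\psi\|_{U^3}$ is large.
\end{proof}

\begin{prop}\label{gowers}
If $\Lambda$ is large, then $\|f_0\|_{U^t}$ is large for some $t=O(1)$. In the tangential case, $f_0$ correlates with a character, and $f_1,f_2$ correlate with elements of $\mathcal M$.
\end{prop}

\begin{proof}
Consider the following assertions about all $1$-bounded triples with $\Lambda_\ell$ large.
\begin{itemize}
\item $\mathsf P(\ell,\sigma)$: the norm $\|f_0\|_\sigma$ is large.
\item $\mathsf Q(\ell,\sigma)$: for a large proportion of $(h,h')$, the function $\Delta_{h,h'}f_1$ correlates with an element of $\mathcal M$.
\end{itemize}
They are related in three ways.

(a) $\mathsf Q(\ell,\sigma)$ implies $\mathsf P(\ell,(\sigma,L,L))$. Apply $\mathsf Q$ to $\overline{\D_1}$, then Lemma \ref{inter}, then Lemma \ref{two}(ii). We use that $\mathcal M$ is closed under products.

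(b) $\mathsf P(\ell,(\sigma,L))$ implies $\mathsf Q(\ell,\sigma)$. Apply $\mathsf P$ to $\overline{\D_0}$, then Lemma \ref{inter} with constant $\chi_h$, then Lemma \ref{two}(i).

(c) If $\ell'/\ell''$ is at least a positive power of $N$, then $\mathsf P(\ell,(\sigma,\ell'))$ and $\mathsf Q(\ell'',\tau)$ imply $\mathsf Q(\ell,(\sigma,\tau))$. Indeed, $\Delta_{h,h'}\D_0$ correlates with $\ell'$-slow functions. By Lemma \ref{inter}, $\Lambda(\chi,\Delta_{h,h'}f_1,\Delta_{h,h'}f_2)$ is often large, with $\chi$ being $\ell'$-slow. So $\Lambda_{\ell''}$ is large on the same triple, and $\mathsf Q(\ell'',\tau)$ applies.

We show by downward induction that $\mathsf Q(\ell,(L,\dots,L))$ holds with $O(1)$ entries. For $\ell\ge LN^{-\kappa}$, use Lemma \ref{local}(ii) and (b). For smaller $\ell$, take $\ell'$ from Lemma \ref{local}(i), and assume the claim for $\ell''=\sqrt{\ell\ell'}$. Each use of (c) and (a) trades one entry $\ell'$ for $O(1)$ entries $L$. Repeating this gives the claim for $\ell$.

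Passing from $\ell$ to $\ell''$ multiplies $\log(L/\ell)$ by $1-1/(4d+2)$. So $O(1)$ steps reach $\ell=1$, and (a) gives the first assertion.

Now let the pair be tangential, and suppose that $\|\D_0\|_{U^{s+2}}$ is large with $s\ge1$. Then $\Delta_{h,0}\D_0$ correlates with some $e_{\phi(h)}$, for $h$ in a large set $\mathcal H\subset\T^s$. Apply Lemma \ref{inter}, with $\chi_h=0$ off $\mathcal H$, and then Lemma \ref{two}(i). For a large proportion of $(h,h')$, all $h^\iota$ lie in $\mathcal H$, and $\sum_\iota(-1)^{|\iota|}\phi(h^\iota)$ lies in a fixed set of controlled size.

Fix its value and $h'$. On a large subset of $\mathcal H$ we then have $\phi=\sum_j\phi_j$, with $\phi_j$ independent of $h_j$. Expand the large quantity $\E_h|\int(\Delta_{h,0}\D_0)e_{\sum\phi_j(h)}|^2$ and apply \eqref{gcs}. This shows that $\|\D_0\|_{U^{s+1}}$ is large.

By induction, $\D_0$ correlates with a character. Lemma \ref{two}(i) gives the assertion on $f_1,f_2$. Then (a), with $\sigma$ empty, gives the assertion on $f_0$.
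\end{proof}

\subsection{Passing to $L^2$}
In the tangential case, let $\mathcal C_0$ be the class of characters, and let $\mathcal C_1=\mathcal C_2=\mathcal M$. In the transversal case, let each $\mathcal C_i$ consist of the functions
\begin{equation}\label{dual}
x\mapsto\E_{h\in\T^t}\prod_{0\ne\iota\in\{0,1\}^t}g_\iota(x+\iota\cdot h),\qquad g_\iota\text{ $1$-slow}.
\end{equation}

\begin{prop}\label{L2}
Let $\|f_i\|_2\le1$, let the other two functions be $1$-bounded, and let $\Lambda$ be large. Then $f_i$ correlates with an element of $\mathcal C_i$. In the tangential case with $i\ne0$, its frequency is within $K/\ell_*$ of $\Xi_K$.
\end{prop}

\begin{proof}
Let $\mathsf H(p)$ be the first assertion, for all $i$, under the hypothesis $\|f_i\|_p\le1$. Proposition \ref{gowers} gives $\mathsf H(\infty)$. In the transversal case we use the symmetry of the three slots. We also first average $f_i$ over an interval of length $1/K$, which hardly changes $\Lambda$.

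Write the conclusion of $\mathsf H(\infty)$ as follows: $|\Lambda|\ge\delta$ implies a correlation of size at least $\delta^{C_0}$. Let $\|f_i\|_p\le1$ and $|\Lambda|\ge\delta$. The part of $f_i$ above height $1/\delta$ has $L^1$ norm at most $\delta^{p-1}$. The remaining part has correlation at least $\delta^{3C_0}$. So $\mathsf H(p)$ holds for $p=3C_0+3$.

Next assume $\mathsf H(p)$, and let $\|f_i\|_{p_1}\le1$, where $p_1=\max(2,pq/2)$. Let $j$ be far from $i$. By Lemma \ref{impr}, $\|\D_j\|_p\lesssim1$. Put $\overline{\D_j}$ in slot $j$, truncate $f_i$ by \eqref{trunc}, and apply $\mathsf H(p)$. Then $\D_j$ correlates with an element of $\mathcal C_j$. In other words, $\Lambda$ is large with this element in slot $j$ and the \emph{untruncated} $f_i$ in slot $i$. Do this for every $j$ that is far from $i$.

In the tangential case, Lemma \ref{two} now gives $\mathsf H(p_1)$, together with the location of the frequency. In the transversal case, $f_i$ correlates with a product of translates of two functions \eqref{dual}. Such a product is an average of functions \eqref{dual}, so $\mathsf H(p_1)$ holds again. After $O(1)$ steps we reach $p=2$.
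\end{proof}

If the estimate of Theorem \ref{single} fails, then by duality and \eqref{trunc} the form $\Lambda$ is large with $z$ in slot $1$ or $2$ and with $1$-bounded functions elsewhere. So Proposition \ref{L2} proves Theorem \ref{single} in the tangential case.

From now on the pair is transversal. By symmetry, it remains to prove that
\begin{equation}\label{goal}
\|f_0\|_2\le1,\quad|f_1|,|f_2|\le1,\quad\Lambda\text{ large}\quad\Longrightarrow\quad f_0\text{ correlates with a character.}
\end{equation}

\subsection{Lowering the degree}\label{nil}
We now use quasipolynomial bounds and the terminology of Appendix \ref{appnil}. The next lemma shows that a bias along $a,b$ forces a degeneracy that involves only their leading coefficients.

\begin{lemma}\label{symbol}
Let $G/\Gamma$ have degree $s\ge2$, and let $F$ have vertical frequency $\zeta$. Let $X_0,X_1,X_2\in\g$ commute and have controlled size. Let $\kappa$ be small and fixed, $\ell\asymp LN^{-\kappa}$, $H\asymp N^{1-\kappa}$ and $n_0\in[N,2N]\cap\Z$. Suppose that for some $y\in G/\Gamma$,
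\[
\E_{x\in[\ell]}\E_{n\in n_0+[H]}F\bigl(\exp(xX_0+a(n)X_1+b(n)X_2)y\bigr)\quad\text{is large.}
\]
Then for every $y'$, and every $F'$ with vertical frequency $\zeta$ and controlled Lipschitz norm, the sequence
\[
F'\bigl(\exp(xX_0+m(a_cX_1+b_cX_2))y'\bigr),\qquad x,m\in\Z\cap[0,LN^{-C\kappa}],
\]
is within $N^{-\kappa/2}$ of a sum of a controlled number of nilsequences of degree $s-1$. Here $C$ does not depend on $\kappa$.
\end{lemma}

\begin{proof}
There are three steps. We may assume $\zeta\ne0$.

\step{Step 1. A factorization on the box.}
Conjugating by an element of controlled size, we may assume that the biased sequence is $F(g(x,n)\Gamma)$, where
\[
g(x,n)=\exp\bigl(xX_0+(a(n)-a(n_0))X_1+(b(n)-b(n_0))X_2\bigr).
\]
Conjugation changes each $X_i$ only by an element of $\g_2$. Replace $a,b$ by Taylor polynomials of degree $d$, with error $O(1/N)$. The result is a polynomial sequence for the filtration $(G_{\lceil i/d\rceil})_i$. By (N3), on the real box $\Omega=[0,\ell]\times[n_0,n_0+H]$ we have
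\begin{equation}\label{fact}
g=\varepsilon g'\gamma.
\end{equation}
All three factors equal the identity at $(0,n_0)$. The function $\log\varepsilon$, which absorbs the Taylor error, is controlled on $\Omega$. The polynomial $\log\gamma$ has rational coefficients with controlled denominators. Finally, $g'$ takes values in a rational subgroup $G'$ of controlled height, with $\zeta(G'\cap G_s)=0$.

\step{Step 2. A factorization into power sums.}
Let $\mathcal P_j$ be the span of the $x^in^\lambda$ of \emph{weight} $i+\lambda/c\le j$. Here $i\ge0$ is an integer, and $\lambda$ lies in the additive monoid generated by $\mathsf E\cup\{1\}$. Call a map $u$ \emph{admissible} if $u(0,n_0)=1$ and $\log u=\sum_ju_j$, where $u_j\in\mathcal P_j\otimes\g_j$ and $|u_j|\le KL^j$ on $\Omega$. By the Baker--Campbell--Hausdorff formula, products and inverses of admissible maps are admissible.

Put $H_j=G'G_j$. Then $H_{j+1}$ is normal in $H_j$, with abelian quotient. We construct admissible factorizations $g=\varepsilon_jg_j\gamma_j$ in which $g_j$ takes values in $H_j$, and $\varepsilon_j,\gamma_j$ have the properties of $\varepsilon,\gamma$. Start with $g_1=g$.

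Given the $j$th factorization, \eqref{fact} yields $g_j=\varepsilon'g'\gamma'$, where $\varepsilon'=\varepsilon_j^{-1}\varepsilon$ and $\gamma'=\gamma\gamma_j^{-1}$. Both take values in $H_j$. Indeed, suppose that they take values in $H_i$ with $i<j$. In $H_i/H_{i+1}$ we have $\bar\gamma'=-\bar\varepsilon'$. This polynomial has controlled denominators, is controlled on $\Omega$, and vanishes at $(0,n_0)$. So it is zero.

In $H_j/H_{j+1}$ we have $\bar g_j=\bar\varepsilon'+\bar\gamma'$. The left side has coordinates in $\mathcal P_j$, of size at most $KL^j$. So every monomial $x^i(n-n_0)^l$ that occurs in $\bar\gamma'$ has $\ell^iH^l\le KL^j$. For small $\kappa$, this forces $i+l/c\le j$. Thus $\bar\gamma'$, and hence $\bar\varepsilon'$, has coordinates in $\mathcal P_j$. Lift both to $\g_j$ by a rational linear section, exponentiate, and absorb them into $\gamma_j$ and $\varepsilon_j$. This gives the next factorization.

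In the end we obtain \eqref{fact} with admissible factors. By \eqref{turan}, a term of weight $j$ in $\log\varepsilon$ then has coefficient $O(N^{C\kappa}L^{-j})$.

\step{Step 3. Symbols.}
For admissible $u$, let $u^{(j)}(x,m)$ be the part of $\log u$ of weight exactly $j$, with $n^c$ replaced by $m$. It is a homogeneous polynomial of degree $j$ with values in $\g_j$. Put $u^*=\exp\sum_{j=1}^su^{(j)}$. The \emph{symbol} of $u$ is $(u^{(j)}\bmod\g_{j+1})_{j\le s}$. Polynomial sequences in $(x,m)$ have symbols in the same way. By the Baker--Campbell--Hausdorff formula, the symbol of a product is determined by the symbols of its factors, by the same rule in both settings.

After moving the base point $y'$ to $\Gamma$, we must consider a linear sequence $g^\sharp(x,m)$ with the same symbol as $g$. So $g''=(\varepsilon^*)^{-1}g^\sharp(\gamma^*)^{-1}$ has the same symbol as $g'$. Hence $g''$ is a polynomial sequence for the filtration $\widetilde G_j=(G'\cap G_j)G_{j+1}$.

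For $x,m\le LN^{-C\kappa}$, with a larger $C$, we have $\log\varepsilon^*=O(N^{-\kappa})$. The sequence $\gamma^*\Gamma$ has controlled period. On each residue class, our sequence is therefore within $N^{-\kappa/2}$ of $F'(g''\gamma_0\Gamma)$, with $\gamma_0$ rational of controlled height. Since $F'$ is invariant under $\widetilde G_s=G'\cap G_s$, this is a nilsequence of degree $s-1$. So is the indicator of the residue class.
\end{proof}

A \textbf{$\kappa$-piecewise nilfunction} is a $1$-bounded function on $\T$ that is a nilfunction on each interval of a partition into intervals of length $\asymp LN^{-\kappa}$.

\begin{prop}\label{lower}
Let $s\ge1$, and let $\kappa$ be small and fixed. Under the hypotheses of Proposition \ref{L2}, $f_i$ correlates with a $\kappa$-piecewise nilfunction of degree $s$.
\end{prop}

\begin{proof}
We use downward induction on $s$, in three steps.

\step{Step 1. The case $s=t-1$.}
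By Proposition \ref{L2}, the Gowers inner product of $f_i$ with some $1$-slow $g_\iota$ is large. Averaging $f_i$ over an interval of length $1/K$, we may assume $\|f_i'\|_2\le K$. As a linear form in one $g_\iota$, the inner product is $\int g_\iota\D$ for a $1$-slow function $\D$.

Put $\overline\D$ in place of $g_\iota$, truncate $f_i$, and apply Gowers--Cauchy--Schwarz. This shows that $\|\D\|_{U^t}$ is large. By Lemma \ref{real}, we may replace $g_\iota$ by a nilfunction times an $L$-slow cutoff, keeping $f_i$ untruncated. Do this for each $\iota$, and then fix $h$ in \eqref{dual}.

\step{Step 2. Reduction to one box.}
Assume the result for some $s\ge2$ and all small $\kappa$. By symmetry, take $i=0$. As in the proof of Proposition \ref{L2}, we may replace $f_1,f_2$ by $\kappa$-piecewise nilfunctions of degree $s$. By (N4), we may assume that each piece has a vertical frequency. Fix the shifts $t_j$ and absorb them.

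Restrict $n$ to an interval of length $N^{1-2\kappa}$, and cut $\T$ into intervals $J$ of length $\asymp LN^{-2\kappa}$. For all but a proportion $O(N^{-\kappa})$ of the $J$, the product
\[
\Phi(x,n)=f_1(x+a(n))f_2(x+b(n)),\qquad x\in J,
\]
involves one piece of each function. Discard the other $J$, and those on which $\E_x|\E_n\Phi|^2$ is not large. For some $n$, the function $f_0$ correlates with the restriction of $\Phi(\cdot,n)$ to the remaining $J$.

Fix such a $J$. Write the two pieces, with arbitrary base points, as $F_j^{y}(x)=F_j(\exp(xX^j)y)$. It suffices to show that, on any interval of length $LN^{-C\kappa}$, every product $F_1^{y_1}F_2^{y_2}$ is uniformly approximable by sums of a controlled number of nilfunctions of degree $s-1$. Indeed, this gives the proposition for $s-1$ with $C\kappa$ in place of $\kappa$.

\step{Step 3. The product has lower degree.}
For some $n'$, the function $\Phi(x,n)\overline{\Phi(x,n')}$ has large mean over $n$ and over $x$ in a coset of $\Z$ within $J$. Apply Lemma \ref{symbol} on the product of four nilmanifolds. It concerns
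\[
\Theta(x,m)=F_1^{y_3}(x+a_cm)\,F_2^{y_4}(x+b_cm)\,\overline{F_1^{y_1}F_2^{y_2}}(x)
\]
on a square of side $\ell'=LN^{-C\kappa}$. For all base points, and on every coset of $\Z^2$, the function $\Theta$ is close to a sum of nilsequences of degree $s-1$.

Multiply each of the three factors of $\Theta$ by a slow cutoff to an interval, so that the product $\Theta_0$ lives on a fixed proportion of the square. Each $F_j$ is Lipschitz and takes a large value, so it has large norm in $L^2$ of Haar measure. By averaging, we can therefore choose the base points so that $\Theta_0$ correlates with $\overline\Theta$. By (N2), $\Theta_0$ has large $U^s$ norm on a large proportion of the cosets of $\Z^2$.

By the two properties of box norms, $\Theta_0$ has large $U^s$ norm on the real square, and then a large box norm along segments in the directions
\[
(-a_c,1),\quad(-b_c,1),\quad\text{and $s-2$ copies of }(1,0).
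\]
The first two factors of $\Theta_0$ are invariant in the first and second direction, respectively. So \eqref{gcs} removes them, and $F_1^{y_1}F_2^{y_2}$, with its cutoff, has large $U^s$ norm on an interval of length $\ell'$.

By Lemma \ref{real}, $F_1^{y_1}F_2^{y_2}$ correlates there with a nilfunction $\Psi$ of degree $s-1$; the cutoff is absorbed into $\Psi$. Apply Lemma \ref{symbol} again, with $X_1=X_2=0$, $F=F_1\otimes F_2\otimes\Psi$ and $F'=F_1\otimes F_2\otimes1$. This gives the required approximation for all base points, on every coset of $\Z$. Interpolating linearly between the points of $K^{-1}\Z$ and using Lemma \ref{real}, we obtain it on the real interval.
\end{proof}

\subsection{Completion of the proof of Theorem \ref{single}}\label{final}
We prove \eqref{goal}. By Proposition \ref{lower} with $s=1$, we may assume that $f_j(y)=c_j(y)e(\xi_j(y)y)$ for $j=1,2$. Here $c_j$ and $\xi_j$ are constant on intervals of length $\asymp LN^{-\kappa}$, and $\xi_j$ is controlled. Again fix and absorb the shifts $t_j$.

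Put $\tau=N^{C\kappa}/L$, and let $U_i$ and $V_j$ be the sets where $\lfloor\xi_1/\tau\rfloor=i$ and $\lfloor\xi_2/\tau\rfloor=j$. Call $(i,j)$ \emph{compatible} if $(a_ci+b_cj)\tau$ is within $O(\tau)$ of a rational of controlled height. Apply Lemma \ref{weyl}(i) on intervals of $n$ of length $N^{1-2\kappa}$. It shows that incompatible pairs contribute little to $\Lambda$.

Each index is compatible with at most $K$ others. Since $|w'|\asymp L/N$, the set of $(x,n)$ with $x+a(n)\in U_i$ and $x+b(n)\in V_j$ has measure $O(|U_i||V_j|)$. So the compatible pairs with $\min(|U_i|,|V_j|)\le\eta$ contribute $O(\sqrt{K\eta})$. There are at most $\eta^{-2}$ other pairs. Hence a single pair has a large contribution.

After mollification, we may thus assume that $f_j=e_{\xi_j}\psi_j$, with $\xi_j\in L^{-1}\Z$ constant and $\psi_j$ being $LN^{-C\kappa}$-slow. By Lemma \ref{weyl}(i) again, $\xi_1a+\xi_2b=r+\vartheta$ with $r\in\cR_K$ and $|\vartheta|_N\le N^{C\kappa}$. Take $\kappa$ small, drop the lower order terms inside $\psi_j$, and use \eqref{riemann}. With $f=f_0e_{\xi_1+\xi_2}$, we find that
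\begin{equation}\label{lin}
\int\!\!\int_\T\varrho(m)f(x)\psi_1(x+a_cN^cm)\psi_2(x+b_cN^cm)\,dx\,dm\quad\text{is large},
\end{equation}
where $\varrho(m)=1_{[1,2^c]}(m)m^{1/c-1}e(\phi(m))$ and $\phi(m)=\sum_\lambda\vartheta_\lambda N^\lambda m^{\lambda/c}$.

Truncate $f$ and apply the generalized von Neumann inequality. Then $\|\varrho\|_{U^3(\R)}$ is large. Put $\vartheta^*=\max_{\lambda<c}|\vartheta_\lambda|N^\lambda$. The derivatives of $\phi$ of order at least $2$ are $O(\vartheta^*)$. By a Vandermonde determinant, at each point one of those of order $5,\dots,|\mathsf E|+4$ has size $\gtrsim\vartheta^*$. Van der Corput's lemma for the third differences of $\phi$, at small increments, therefore shows that $\vartheta^*$ is controlled.

So $\varrho$ is close in $L^1$ to a character times a function with bounded support and controlled $C^2$ norm. Make this replacement. Then \eqref{lin} equals
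\[
\sum_{\xi,\eta\in L^{-1}\Z}\widehat f(-\xi-\eta)\widehat\psi_1(\xi)\widehat\psi_2(\eta)\,\widehat\varrho\bigl(-N^c(a_c\xi+b_c\eta)\bigr),
\]
which is at most $K\|\widehat f\|_\infty$ by the Schur test. This proves \eqref{goal} and Theorem \ref{single}. \qed

\appendix
\section{Exponential sums and improving estimates}
For a power sum $\theta$ with exponents in a fixed finite set, and an interval $J\subset[N,3N]$, Tur\'an's inequality \cite{Naz} gives
\begin{equation}\label{turan}
\max_\lambda|\theta_\lambda|N^\lambda\lesssim(N/|J|)^{C}\sup_J|\theta|.
\end{equation}
For $r\in\cR_K$, splitting into residue classes gives
\begin{equation}\label{riemann}
\frac1N\sum_{n\in J}e(r(n))\psi(n)=\frac{\mathfrak s(r)}N\int_J\psi+O\bigl(K^C(\|\psi'\|_\infty+\|\psi\|_\infty/N)\bigr).
\end{equation}

\begin{lemma}\label{weyl}
Let $K\ge2$, let $\theta\in\R^{\mathsf E}$ have coefficients at most $K$, and let $J\subset[N,2N]$ be an interval.
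\begin{enumerate}
\item[(i)] Let $\kappa$ be small, $|J|\asymp N^{1-\kappa}$, and $K\le N^{\kappa'}$ with $\kappa'$ small in terms of $\kappa$. If $|\E_{n\in J}e(\theta(n))|\ge1/K$, then $|\theta-r|_N\le N^{C\kappa}$ for some $r\in\cR_{K^{O_\kappa(1)}}$. Here $C$ does not depend on $\kappa$.
\item[(ii)] If $|\sum_{n\in J}e(\theta(n))|\ge N/K$, then $|\theta-r|_N\le K^C$ for some $r\in\cR_{K^C}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) On $J$, replace $\theta$ by a Taylor polynomial with error $O(1/N)$. Weyl's inequality \cite[Proposition 4.3]{GT} gives a rational polynomial $r'$, with denominators $K^{O_\kappa(1)}$, such that $|\theta-r'|\le K^{O_\kappa(1)}$ on $J$. Then $|J|^{\deg r'}\lesssim K^{O_\kappa(1)}N^c$, so $\deg r'\le c$. Apply \eqref{turan} to $\theta-r'$, and put $r=r'-r'(0)$.

(ii) If $K$ exceeds a small power of $N$, take $r=0$. Otherwise, (i) applies on a subinterval. By \eqref{riemann}, $|\int_Je(\theta-r)|\gtrsim N/K$. Van der Corput's lemma bounds this integral by $O(N|\theta-r|_N^{-\kappa})$.
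\end{proof}

\begin{lemma}\label{impr}
There is $q\in(1,2)$ with the following property. Let $\theta\in\{a,b,w\}$ and $\ell=N^{\deg\theta}$, and let $\mu_\theta$ be the law of $\pm\theta(n)+t_0$. Then
\[
\|u*\mu_\theta\|_{L^2(\R)}\lesssim\ell^{1/2-1/q}\|u\|_{L^q(\R)},\qquad
\|u*\mu_\theta\|_{L^2(J)}\lesssim\|u\|_{L^q(CJ)}\quad(|J|\asymp\ell).
\]
If $\deg\theta=c$, then convolution with $\mu_\theta$ on $\T$ is bounded from $L^2$ to $L^{q'}$, and from $L^{pq/2}$ to $L^p$ for $p\ge2$.
\end{lemma}

\begin{proof}
By Lemma \ref{weyl}(ii), $|\widehat\mu_\theta|\ge1/K$ only on a set of measure $K^C/\ell$. So $\int|\widehat\mu_\theta|^r\lesssim1/\ell$ for some $r>2$. Put $1/q=1/2+1/r$, and use the inequalities of H\"older and Hausdorff--Young. The local form follows because $\mu_\theta$ is supported in $[-C\ell,C\ell]$. The rest follows by duality and by interpolation with $L^\infty$.
\end{proof}

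\begin{lemma}\label{pert}
There is $\kappa_1>0$ with the following property. Let $\eps$ be small, and let $\|u\|_2,\|v\|_2\lesssim\eps$ on $\T$. Suppose that $|u|$, $|v|$ and $1/\eps$ are $N^{o(1)}$. Then
\[
A_N(|u|,1)+A_N(1,|v|)+A_N(|u|,|v|)\le\eps^{\kappa_1}
\]
outside a set of measure $\eps^{2+\kappa_1}$.
\end{lemma}

\begin{proof}
The first two terms have $L^{q'}$ norm $O(\eps)$, and $q'>2$. For the third, take a kernel $\phi(t)\asymp\ell_*^{-1}(1+|t|/\ell_*)^{-2}$ with spectrum in $[-1/\ell_*,1/\ell_*]$, and put $\nu^2=(|u|^2+|v|^2)*\phi$. On intervals of length $O(\ell_*)$, the function $\nu$ is constant up to a bounded factor and dominates the $L^2$ norms of $u,v$.

Put $K=\eps^{-1/2}$. By the local form of Lemma \ref{impr} for $w$, the parts where $|u|>K\nu$ or $|v|>K\nu$ contribute $O(K^{1-2/q}\eps^2)$ in $L^1$. The rest is $O(K^2\E_n\nu^2(x+a(n)))$.

For $|\zeta|\le1/\ell_*$, Lemma \ref{weyl}(ii) gives $\E_ne(\zeta a(n))=\int_1^2e(\zeta a(Nt))\,dt+O(N^{-\kappa})$, because only $r=0$ can occur. The law of $a(Nt)$ has bounded density on $\T$. So $\E_n\nu^2(x+a(n))$ is $O(\eps^2)$ plus a function of $L^2$ norm $N^{-\kappa+o(1)}$. Chebyshev's inequality completes the proof.
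\end{proof}

\section{Nilsequences and nilfunctions}\label{appnil}
We follow \cite{Leng,LSS}. A nilmanifold $G/\Gamma$ of degree $s$ carries a filtration $G=G_0=G_1\supset\dots\supset G_{s+1}=\{1\}$, with Lie algebras $\g_j$. We always require dimension $\log^{O(1)}(1/\delta)$ and controlled complexity. These bounds persist under products, and under passage to rational subgroups, quotients and conjugates of controlled height \cite[Appendix B]{Leng}.

A \textbf{nilsequence} is $F(g(n)\Gamma)$, where $g$ is a polynomial sequence on $\Z$ or $\Z^2$ and $F$ has controlled Lipschitz norm. A \textbf{nilfunction} is $t\mapsto F(\exp(tX)y)$ on $\R$, with $X$ of controlled size. The function $F$ has \textbf{vertical frequency} $\zeta$ if $F(hy)=e(\zeta(h))F(y)$ for $h\in G_s$; the size of $\zeta$ is always controlled. We use four known facts.

\begin{itemize}
\item[(N1)] A $1$-bounded sequence with large $U^{s+1}$ norm on an interval correlates there with a nilsequence of degree $s$. This is the main theorem of \cite{LSS}.
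\item[(N2)] Conversely, a $1$-bounded sequence on a box that correlates with a nilsequence of degree $s$ has large $U^{s+1}$ norm; see \cite[Appendix G]{GTZ4}, and \cite[Appendix B]{LSS} for the bounds. The proof, by vertical Fourier expansion and differencing, is the same on $\Z$ and $\Z^2$.
\item[(N3)] Let $F$ have vertical frequency $\zeta\ne0$, and let $g(0)=1$. Suppose that $F(g(n)\Gamma)$ has large mean on a box whose sides exceed a suitable controlled bound. Then $g=\varepsilon g'\gamma$, with polynomial factors that equal $1$ at the origin. Here $\varepsilon$ is smooth on the box, $\gamma$ is rational, and $g'$ takes values in a rational subgroup $G'$ with $\zeta(G'\cap G_s)=0$, all with controlled bounds \cite[Corollary 5.5]{LSS}.
\item[(N4)] To within any accuracy $1/K$, the function $F$ is uniformly a sum of a controlled number of functions with vertical frequencies and controlled Lipschitz norms \cite[Appendix A]{Leng}.
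\end{itemize}

The next lemma adapts the linearization of polynomial orbits in \cite[Appendix C]{GTZ}.

\begin{lemma}\label{real}
Let $F(g(n)\Gamma)$ be a nilsequence of degree $s\ge1$ on $\Z$, and let $\chi$ be $1$-slow and supported in $[-1,1]$. Then $\sum_n\chi(t-n)F(g(n)\Gamma)$ is a nilfunction of degree $s$. Consequently, a $1$-slow function with large $U^{s+1}$ norm on a real interval correlates there with a nilfunction of degree $s$.
\end{lemma}

\begin{proof}
Multiplying $g$ on the right by a $\Gamma$-valued polynomial sequence, we may assume that it has controlled coefficients. Let $\mathcal G_j$ be the group of maps $u(t)=\exp\sum_iX_it^i$ with $X_i\in\g_{i+j}$. Put $\widetilde G=\mathcal G_1\rtimes\R$, with product $(u,t)(u',t')=(u\,u'(\cdot+t),t+t')$. The groups $\widetilde G,\mathcal G_2,\dots,\mathcal G_s$ form a filtration of degree $s$. Let $\widetilde\Gamma$ consist of the $(u,t)$ with $u(\Z)\subset\Gamma$ and $t\in\Z$.

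The products of a Mal'cev basis with powers of $t$, together with the shift, give a rational basis with controlled structure constants. Its integer span is commensurable with $\log\widetilde\Gamma$ up to a controlled factor. So $\widetilde G/\widetilde\Gamma$ has controlled complexity.

The map $t\mapsto(g^{-1}g(\cdot+t),t)$ is a one-parameter subgroup with controlled generator. The function
\[
\widetilde F(u,t)=\sum_n\chi(t-n)F\bigl((gu)(n-t)\Gamma\bigr)
\]
is right $\widetilde\Gamma$-invariant and has controlled Lipschitz norm. On this subgroup it equals the required function.

For the last assertion, sample the given function on a sufficiently fine grid $K^{-1}\Z$, apply (N1), and use the first assertion.
\end{proof}

\section{A combinatorial counting estimate}
The next lemma is a version of the heavy-path decomposition of a tree, for graphs in which only short cycles are constrained.

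\begin{lemma}\label{cover}
Let a graph have at most $B\ge2$ vertices, and let each edge have an integer level. Let $p\ge1$ be an integer. Suppose that the endpoints of an edge of level $l$ are never joined by a path of length at most $2\log_2(4B)$ whose edges all have level at least $l+p$. Then each edge can be assigned to one of its endpoints so that every vertex receives $O(p\log B)$ distinct levels.
\end{lemma}

\begin{proof}
Let $d_l$ be the distance in the graph of edges of level at least $l$, and put $P_l(v)=\sum_u2^{-d_l(v,u)}$. Then $1\le P_l(v)\le B$, and $P_l(v)$ is non-increasing in $l$.

Assign an edge $vv'$ of level $l$ to $v$ if $P_{l+p}(v)\le P_{l+p}(v')$, breaking ties arbitrarily. For every $u$, the term $2^{-d_l(v,u)}$ is at least the larger of $2^{-d_{l+p}(v,u)}$ and $2^{-1-d_{l+p}(v',u)}$. By hypothesis, the smaller of these is at most $1/(4B)$. Hence
\[
P_l(v)\ge P_{l+p}(v)+\tfrac12P_{l+p}(v')-\tfrac14\ge\tfrac54P_{l+p}(v).
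\]
So $v$ receives at most $\log_{5/4}B$ levels in each residue class modulo $p$.
\end{proof}

\end{document}
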